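\documentclass[11pt, letterpaper]{amsart}

\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage[text={6.5in, 9in}, centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Direction of vorticity in 3D MHD]{On the direction of vorticity and regularity in 3D magnetohydrodynamics.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that solutions of the viscous, resistive 3D magnetohydrodynamic equations remain regular as long as the direction of the vorticity is uniformly continuous in space on the region where the vorticity is large. The modulus of continuity is arbitrary, anti-parallel vorticity is allowed, and nothing is assumed about the magnetic field, the current, or the rate of a possible blow-up. In particular, the Constantin--Fefferman criterion holds for 3D MHD. The result is local and applies to suitable weak solutions. The proof combines a uniform-in-time bound on the area of vorticity level sets, obtained from covers in physical scales, with an anti-dynamo theorem for scaling-critical planar flows.
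\end{abstract}

\maketitle

\section{Introduction.}

In a turbulent conducting fluid the vorticity and the current gather on thin, elongated structures, near which the motion looks almost two-dimensional (cf. \cite{DB}). Two-dimensional solutions of the magnetohydrodynamic equations (MHD) are globally regular \cite{SeTe}, so it is natural to ask whether this geometry prevents singularities in 3D. The usual measure of local two-dimensionality is the coherence of the direction $\xi=\omega/|\omega|$ of the vorticity $\omega$. This paper shows that coherence of $\xi$ is by itself sufficient for regularity, whatever the magnetic field does.

It is useful to recall the fluid case first. Constantin and Fefferman \cite{CoFe93} proved that a solution of the 3D Navier--Stokes equations (NSE) is regular if
\begin{equation}\label{eq:CF}
|\xi(x,t)\times\xi(y,t)|\leq \gamma(|x-y|)\qquad\text{whenever } |\omega(x,t)|>M \text{ and } |\omega(y,t)|>M,
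\end{equation}
with $\gamma(s)=Cs$. Beir\~ao da Veiga and Berselli \cite{BeBe} reached $\gamma(s)=Cs^{1/2}$, and this was localized in \cite{Gr09}. Giga and Miura \cite{GiMi} allowed any modulus of continuity for $\xi$ under a Type I bound, and logarithmic conditions on the mean oscillation of $\xi$ are studied for critical point singularities in \cite{Gr26}. By controlling the absolute flux of vorticity, Lei, Ren and Tian \cite{LRT} obtained regularity when the large vorticity lies in a fixed double cone. They also treated \eqref{eq:CF} with a constant $\gamma<1$ when $M=0$.

For 3D MHD, conditions on the \emph{size} of the velocity alone are known to imply regularity \cite{HeXin2,CMZ,WaZh}, but geometric conditions have been harder to transfer. They were first studied by Wu \cite{Wu00,Wu2002}. He and Xin \cite{HeXin2} gave a criterion free of the magnetic field, namely that
\begin{equation}\label{eq:HX}
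|\omega(x+y,t)-\omega(x,t)|\leq C|\omega(x+y,t)|\,|y|^{1/2}
\end{equation}
in the region of large vorticity. This restricts the magnitude of $\omega$ as well as its direction. The recent moving-direction criteria of \cite{Guo} involve components of the magnetic field and the current. The obstruction is noted by Bradshaw and Gruji\'c \cite{BrGr}, who assume a form of \eqref{eq:HX} in their study of enstrophy concentration: coherence of $\xi$ depletes vortex stretching, but not the remaining terms in the enstrophy balance. To our knowledge it has remained open whether \eqref{eq:CF} implies regularity for 3D MHD, even when $\gamma(s)=Cs$.

We reach two conclusions: (1) at every singular point of a suitable weak solution there are arbitrarily large vorticity vectors, at a common time and arbitrarily close to the point, whose lines meet at an angle bounded away from zero; and (2) condition \eqref{eq:CF}, with any threshold $M$ and any $\gamma$ vanishing at $0^+$, implies regularity for the Cauchy problem. Both hold for all positive values of the viscosity and the resistivity (see Theorems \ref{thm:main} and \ref{thm:global}).

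Our argument has a parallel in the strategy of \cite{BrGr}, which builds on \cite{DaGr3}. There, a hypothesis on the vorticity in the region of intense activity is combined with summation over covers of bounded multiplicity, so that a flux at small physical scales can be compared with a quantity at the integral scale. We make a similar comparison for the absolute vorticity flux of \cite{LRT}. When $M>0$, that flux is controlled in \cite{LRT} by the Kelvin--Helmholtz structure of the vorticity equation, which the Lorentz force destroys. We use covers instead. A coherent vortex line can turn back only where the vorticity is small, and a cover adapted to the local scale of regularity shows that the interface available for turning has bounded area, uniformly in time (see Sections 2 and 4). This gives a scaling-critical bound for the velocity and shows that it is asymptotically planar.

A critical bound for the velocity does not by itself control the magnetic field, which could still be amplified by dynamo action. In Section 5 we exclude this with a Liouville theorem modeled on the anti-dynamo theorem of Zeldovich \cite{Ze}. The statement for the Cauchy problem follows in Section 6.

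\section{Adapted Covers and Level Sets.}

This section shows how a cover by cubes of varying size controls the level sets of a function. The covers in \cite{BrGr} have a single scale and a bounded number of elements. Ours mix all dyadic scales, with a bound on the number of elements at each scale. We write $B_r(x)$ for the open ball in $\R^3$ and $B_r=B_r(0)$.

\begin{definition}\label{def:cover}
Let $K\geq1$ and $0<R\leq1$. A family of dyadic cubes of side at most $R$ is a {\em $K$-adapted cover of $B_R$ for the function $f$} if it covers $B_R$ up to a null set, it contains at most $Ks^{-5/3}$ cubes of each side $s$, and on each of its cubes of side $s$ the function $f$ is smooth and satisfies
\[
|\nabla^{12}f|\leq Ks^{-14}.
\]
\end{definition}

In the application $f$ is a component of the vorticity, whose natural size at scale $s$ is $s^{-2}$. The essential point is that $5/3<2$. The number $12$ is simply a sufficiently high order of differentiation.

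\begin{lemma}\label{lem:cover}
If $B_R$ has a $K$-adapted cover for $f$, then, for every $\lambda\geq1$,
\[
\int_{B_R\cap\{|f|\leq\lambda\}}|\nabla f|\,dx\leq C(K)\,\lambda R^{1/6}.
\]
\end{lemma}

\begin{proof}
We use polynomial approximation, in the manner of Yomdin \cite{Yo}. Take a cube of the cover, of side $s$, and a segment crossing it parallel to a coordinate axis. Divide the segment into $n=\lceil (Ks^{-2})^{1/12}\rceil$ intervals of length $h=s/n$, so that $Ks^{-14}h^{12}\leq1\leq\lambda$. On each such interval $I$, the Taylor polynomial $p$ of degree $11$ of the restriction of $f$ satisfies
\[
|f-p|\leq\lambda,\qquad |f'-p'|\leq\lambda/h.
\]
Since $p$ has at most $11$ intervals of monotonicity,
\[
\int_{I\cap\{|f|\leq\lambda\}}|f'|\leq\lambda+\int_{I\cap\{|p|\leq2\lambda\}}|p'|\leq45\lambda.
\]
Sum over the intervals, integrate in the two transverse variables, and add the three coordinate directions. The cube contributes at most $135\lambda ns^2\leq C(K)\lambda s^{11/6}$. All cubes of side $s$ together therefore contribute at most $C(K)\lambda s^{1/6}$, and we sum over dyadic $s\leq R$.
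\end{proof}

By the coarea formula, the lemma bounds the area of $\{f=c\}\cap B_R$, averaged over $|c|\leq\lambda$, by a multiple of $R^{1/6}$.

\section{Coherence and Regularity.}

Fix a viscosity $\nu>0$ and a resistivity $\eta>0$. The velocity $u$, the magnetic field $b$ and the total pressure $P$ satisfy
\begin{align}
u_t-\nu\Delta u+(u\cdot\nabla)u-(b\cdot\nabla)b+\nabla P&=0,\label{eq:u}\\
b_t-\eta\Delta b-\nabla\times(u\times b)&=0,\label{eq:b}\\
\nabla\cdot u=\nabla\cdot b&=0.\notag
\end{align}
We write $v=(u,b)$, $\omega=\nabla\times u$, $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$. The spatial mean of $f$ over $B_r$ is denoted $(f)_r$, and in $L^qL^p$ the first exponent refers to time. The system is invariant under translations and under the scaling $(v,P)\mapsto(rv,r^2P)(rx,r^2t)$, so it suffices to study the origin for a solution defined in $Q_4$.

A \emph{suitable weak solution} in $Q_4$ is a distributional solution with $v\in L^\infty L^2\cap L^2H^1(Q_4)$ and $P\in L^{3/2}(Q_4)$ such that, for a.e. $t$ and all non-negative $\phi\in C_0^\infty(B_4\times(-16,0])$,
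\begin{align}
\int|v|^2\phi\,(x,t)\,dx&+2\int_{-16}^t\int\big(\nu|\nabla u|^2+\eta|\nabla b|^2\big)\phi\,dx\,ds\notag\\
&\leq\int_{-16}^t\int\Big(|v|^2\partial_s\phi+\big(\nu|u|^2+\eta|b|^2\big)\Delta\phi\Big)\,dx\,ds\label{eq:LEI}\\
&\qquad+\int_{-16}^t\int\Big(\big(|v|^2+2P\big)u-2(u\cdot b)b\Big)\cdot\nabla\phi\,dx\,ds.\notag
\end{align}
A function of time may be subtracted from $P$ without affecting this definition. We take the representative of $\omega$ that is continuous in time with values in distributions. A point $z\in B_4\times(-16,0]$ is \emph{regular} if $v$ is essentially bounded in some $Q_r(z)$, and \emph{singular} otherwise. Set
\[
H(r)=\frac1{r^2}\int_{Q_r}|v|^3\,dx\,dt,\qquad D(r)=\frac1{r^2}\int_{Q_r}|P-(P)_r|^{3/2}\,dx\,dt.
\]
We use the following form of the Caffarelli--Kohn--Nirenberg theory \cite{CKN} for MHD (see \cite{HeXin1,MNS,KaLe}).

\begin{theorem}[Partial regularity]\label{thm:CKN}
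There are positive constants $\varepsilon_*$ and $C_k$, $k\geq0$, depending only on $\nu$, $\eta$ and $k$, such that the following holds for suitable weak solutions.
\begin{itemize}
\item[(i)] If $H(r)+D(r)\leq\varepsilon_*$, then $|\nabla^kv|\leq C_kr^{-1-k}$ in $Q_{r/2}$ for all $k$. The same is true for translated cylinders contained in $Q_4$.
\item[(ii)] The singular set has zero one-dimensional parabolic Hausdorff measure. If $z$ is regular, then $\partial_t\omega$ and all spatial derivatives of $v$ are bounded in some $Q_r(z)$.
\end{itemize}
\end{theorem}

\begin{remark}
This theorem is usually stated with $\nu=\eta=1$. We recall Lin's argument \cite{Lin} to make clear that the normalization plays no role. Let $\bar v_r$ be the mean of $v$ over $Q_r$, and put
\[
Y(r)=\Big(r^{-5}\int_{Q_r}|v-\bar v_r|^3\,dx\,dt\Big)^{1/3}+r^{-1}D(r)^{2/3}.
\]
Along a sequence of solutions with $|\bar v_1|+Y(1)\to0$, the fields $(v-\bar v_1)/Y(1)$ are compact in $L^3(Q_{3/4})$, by the local energy inequality for $v-\bar v_1$. Any limit consists of a solution of the Stokes system and a solution of the heat equation, with no coupling between them. The normalized pressures are harmonic up to a term tending to zero in $L^{3/2}$. Hence $\limsup Y(\kappa)/Y(1)\leq C\kappa^{2/3}$ for $\kappa\leq1/2$. It follows that, for a fixed small $\kappa$, we have $Y(\kappa r)\leq Y(r)/2$ whenever $r|\bar v_r|+rY(r)$ is small. Iterating about each center gives H\"older continuity. The derivative bounds then follow from interior estimates for the heat operator, applied in turn to $b$ and $\omega$.

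For (ii), put $X=H+D$ and $E(r)=r^{-1}\int_{Q_r}|\nabla v|^2$. Interpolation and \eqref{eq:LEI} bound $r^{-2}\int_{Q_r}|v-(v)_r|^3$ by $CE(r)^{3/4}(1+X(2r))$. Splitting off the mean of $v$ and the harmonic part of $P$ then gives
\[
X(\kappa r)\leq C\kappa X(2r)+C\kappa^{-2}E(r)^{3/4}\big(1+X(2r)\big).
\]
Thus $E(r)\to0$ implies regularity, and the usual covering argument applies. Throughout, $\nu$ and $\eta$ affect only the constants.
\end{remark}

By (ii), almost every $t$ is a \emph{regular time}, meaning that all points of $B_4\times\{t\}$ are regular. At such times $\omega(\cdot,t)$ is smooth. Our only assumption is the following.

\begin{itemize}
\item[(A)] {\bf Coherence Assumption.} For every $\varepsilon>0$ there exist $M_\varepsilon\geq1$ and $r_\varepsilon\in(0,1)$ such that, for almost every $t\in(-r_\varepsilon^2,0)$,
\[
|\xi(x,t)\times\xi(y,t)|\leq\varepsilon
\]
for all $x,y\in B_{r_\varepsilon}$ with $|\omega(x,t)|>M_\varepsilon$ and $|\omega(y,t)|>M_\varepsilon$.
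\end{itemize}

\begin{remark}
Assumption (A) follows from \eqref{eq:CF} whenever $\gamma(0^+)=0$, and hence from \eqref{eq:HX}. It does not distinguish $\xi$ from $-\xi$, so it admits the quadrupolar vorticity found around current sheets. It compares directions only at equal times, and places no restriction on how the common direction moves.
\end{remark}

\begin{theorem}\label{thm:main}
If a suitable weak solution of 3D MHD in $Q_4$ satisfies (A), then the origin is a regular point.

Consequently, if the origin is singular, there exist $x_n,y_n\to0$ and regular times $t_n\uparrow0$ such that
\[
|\omega(x_n,t_n)|\to\infty,\qquad|\omega(y_n,t_n)|\to\infty,\qquad\inf_n|\xi(x_n,t_n)\times\xi(y_n,t_n)|>0.
\]
\end{theorem}

The second statement follows from the first by negating (A). The estimates needed for the first are collected in Section \ref{sec:bounds}, and the proof is completed in Section \ref{sec:proof}.

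\section{Bounds.}\label{sec:bounds}

From now on, constants $C$ may depend on the solution, but not on the time, the scale or the direction under consideration. We extend $v$ by zero outside $Q_4$. By interpolation, $v\in L^{10/3}(\R^3\times\R)\cap L^2L^5$. Using the Riesz transforms $\mathcal R_i$, write
\[
P=P_1+P_2,\qquad P_1=\sum_{i,k}\mathcal R_i\mathcal R_k(u_iu_k-b_ib_k).
\]
Then $P_1\in L^{5/3}(\R^3\times\R)$, while $P_2\in L^{3/2}(Q_4)$ is harmonic in $x$. In particular,
\[
m(t):=\sup_{B_3}|\nabla P_2(\cdot,t)|\in L^{3/2}(-16,0).
\]

We begin with the level sets of the vorticity. The next estimate does not use (A). For 3D NSE, time-averaged bounds on the area of vorticity level sets go back to Constantin \cite{Co90}; here we need a bound that is uniform in time. The count of bad cubes is the one behind the box-counting estimate in \cite{RoSa}.

\begin{lemma}\label{lem:level}
For all regular times $t\in(-1,0)$, all unit vectors $e$, all $0<R\leq1$ and all $\lambda\geq1$,
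\[
\int_{B_R\cap\{|\omega(\cdot,t)\cdot e|\leq\lambda\}}|\nabla(\omega\cdot e)(x,t)|\,dx\leq C\lambda R^{1/6}.
\]
\end{lemma}

\begin{proof}
We construct an adapted cover. Let $F=|v|^{10/3}+|P_1|^{5/3}$, an integrable, non-negative density. Let $\varepsilon_1>0$ and $s_0\leq1/4$ be small constants, and let $s_*$ be the largest dyadic number not exceeding $\min\{R,s_0\}$. Consider the dyadic cubes $q$ that meet $B_R$ and have side $s\leq s_*$. Denote the center of $q$ by $x_q$. Call $q$ \emph{good} if
\[
\int_{Q_{2s}(x_q,t)}F\leq\varepsilon_1s^{5/3},
\]
and \emph{bad} otherwise.

For a good cube, H\"older's inequality gives
\[
\frac1{s^2}\int_{Q_{2s}(x_q,t)}\Big(|v|^3+|P(x,\tau)-P_2(x_q,\tau)|^{3/2}\Big)\,dx\,d\tau\leq C\varepsilon_1^{9/10}+Cs^{5/2}\int_{-16}^0m^{3/2}\,d\tau.
\]
Replacing $P_2(x_q,\tau)$ by the spatial mean of $P$ costs only a constant factor. We can therefore fix $\varepsilon_1$ and $s_0$, independently of $t$, $e$ and $R$, so that Theorem \ref{thm:CKN}(i) applies in $Q_{2s}(x_q,t)$. Since $q\subset B_s(x_q)$, we obtain $|\nabla^{12}\omega(\cdot,t)|\leq Cs^{-14}$ on $q$.

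For fixed $s$ and $t$, the cylinders $Q_{2s}(x_q,t)$ have bounded multiplicity. Summing the integrals of $F$ over them shows that there are at most $Cs^{-5/3}$ bad cubes of side $s$. Their total volume is at most $Cs^{4/3}$, so the maximal good cubes cover $B_R$ up to a null set. A maximal good cube of side $s<s_*$ has a bad parent, so there are at most $Cs^{-5/3}$ of these. There are at most $Cs_0^{-3}$ cubes of side $s_*$.

The maximal good cubes thus form a $K$-adapted cover of $B_R$ for $\omega(\cdot,t)\cdot e$, with $K$ independent of $t$, $e$ and $R$. Lemma \ref{lem:cover} concludes the proof.
\end{proof}

Next we compare the vorticity flux at an arbitrary scale $r$ with the flux at an integral scale $R$. The device of reversing $\omega$ according to the sign of one component is taken from \cite{LRT}.

\begin{lemma}\label{lem:flux}
Let $t\in(-1,0)$ be a regular time, $0<R\leq1$ and $M\geq1$. Suppose that $|\omega|\leq2|\omega\cdot e|+M$ on $B_R\times\{t\}$ for some unit vector $e$. Then, for all $x\in\R^3$ and $r>0$,
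\begin{equation}\label{eq:flux}
\frac1r\int_{B_r(x)\cap B_R}|\omega(y,t)|\,dy\leq4\int_{\partial B_R}|\omega(y,t)|\,d\sigma+CMR^{1/6}.
\end{equation}
\end{lemma}

\begin{proof}
Put $f=\omega\cdot e$ and $W=\chi(f/M)\,\omega$, where $\chi(s)=\max\{-1,\min\{s,1\}\}$. The field $W$ is Lipschitz, $|W|\leq|\omega|$, and $W\cdot e\geq|f|-M$. Hence
\begin{equation}\label{eq:W}
|\omega|\leq2\,W\cdot e+3M\qquad\text{in }B_R.
\end{equation}
Since $\nabla\cdot\omega=0$, and $|\omega|\leq3M$ where $|f|\leq M$, we have almost everywhere in $B_R$
\[
|\nabla\cdot W|\leq\frac{|\omega\cdot\nabla f|}{M}\,\mathbf 1_{\{|f|\leq M\}}\leq3|\nabla f|\,\mathbf 1_{\{|f|\leq M\}}.
\]
Apply the divergence theorem on $B_R\cap\{y\cdot e>c\}$ and use Lemma \ref{lem:level} with $\lambda=M$. For every $c$,
\[
\int_{B_R\cap\{y\cdot e=c\}}W\cdot e\,d\sigma\leq\int_{\partial B_R}|\omega|\,d\sigma+CMR^{1/6}.
\]
By \eqref{eq:W}, the integral of $|\omega|$ over the same section is at most $2\int_{\partial B_R}|\omega|\,d\sigma+CMR^{1/6}$. Integrating over $|c-x\cdot e|<r$ gives \eqref{eq:flux}.
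\end{proof}

For the rest of this section and the next we assume (A). The following lemma contains everything we take from that assumption. Note that the axis in \eqref{eq:planar} does not depend on time.

\begin{lemma}\label{lem:velocity}
There exist $r_0\in(0,1)$, $\Gamma>0$ and a unit vector $e_*$ such that
\begin{equation}\label{eq:morrey}
\|u(t)\|_{L^{5/3}(B_r(x))}\leq\Gamma r^{4/5}\qquad\text{for a.e. }t\in(-r_0^2,0)\text{ and all }B_r(x)\subset B_{r_0},
\end{equation}
and
\begin{equation}\label{eq:planar}
\lim_{r\to0}\ \esssup_{-r^2<t<0}\ \frac1r\int_{B_r}|\omega(x,t)\times e_*|\,dx=0.
\end{equation}
\end{lemma}

\begin{proof}
Use (A) with $\varepsilon=1/2$ and write $M=M_{1/2}$. For almost every $t\in(-r_{1/2}^2,0)$ there is a unit vector $e(t)$ such that
\[
|\omega|\leq2|\omega\cdot e(t)|+M\qquad\text{on }B_{r_{1/2}}\times\{t\}.
\]
Indeed, take the direction of the vorticity at any point of this ball where $|\omega|>M$, or any unit vector if there is no such point. Thus \eqref{eq:flux} holds at these times for every $R<r_{1/2}$.

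Call $R<r_{1/2}$ a \emph{regular radius} if all points of $\partial B_R\times\{0\}$ are regular. The singular set at time $0$ has zero length, and so does its image under $x\mapsto|x|$. Hence almost every $R<r_{1/2}$ is a regular radius. For such $R$, compactness of the sphere shows that $\omega(\cdot,t)\to\omega(\cdot,0)$ uniformly on $\partial B_R$ as $t\uparrow0$.

Fix a regular radius $R_0$, and let $\mu_t$ be the measure with density $|\omega(\cdot,t)|\mathbf 1_{B_{R_0}}$. By \eqref{eq:flux}, there is $r_0\leq R_0/2$ such that
\begin{equation}\label{eq:mu}
\mu_t(B_r(x))\leq Cr\qquad\text{for a.e. }t\in(-r_0^2,0),\text{ all }x\in\R^3\text{ and all }r>0.
\end{equation}

To prove \eqref{eq:morrey}, let $\tilde u=\nabla\times(-\Delta)^{-1}(\omega\mathbf 1_{B_{R_0}})$. For any $r>0$,
\[
|\tilde u(y,t)|\leq C\sum_{s\in\{2^jr\,:\,j\in\mathbb Z\}}s^{-2}\mu_t(B_s(y)).
\]
The terms with $s>r$ add up to at most $C/r$. For $s\leq r$, Fubini's theorem and \eqref{eq:mu} give
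\[
\int_{B_r(x)}\mu_t(B_s(y))^{5/3}\,dy\leq Cs^{2/3}\,s^3\,\mu_t(B_{2r}(x))\leq Cs^{11/3}r,
\]
so the corresponding term has norm at most $Cs^{1/5}r^{3/5}$ in $L^{5/3}(B_r(x))$. Summing, we find $\|\tilde u(t)\|_{L^{5/3}(B_r(x))}\leq Cr^{4/5}$. The difference $u-\tilde u$ is harmonic in $B_{R_0}$ and is bounded in $L^1(B_{R_0})$ uniformly in $t$. It is therefore uniformly bounded in $B_{R_0/2}$, and \eqref{eq:morrey} follows.

To prove \eqref{eq:planar}, we distinguish two cases according to the vorticity at the final time.

Suppose first that $|\omega(y,0)|\leq L$ for some constant $L$ and all regular points $(y,0)$ near the origin. For every sufficiently small regular radius $R$, \eqref{eq:flux} yields
\[
\limsup_{r\to0}\ \esssup_{-r^2<t<0}\ \frac1r\int_{B_r}|\omega|\,dx\leq16\pi LR^2+CMR^{1/6}.
\]
Letting $R\to0$ proves \eqref{eq:planar} for any choice of $e_*$.

Otherwise there are regular points $(y_k,0)$ with $y_k\to0$ and $|\omega(y_k,0)|\to\infty$. Passing to a subsequence, we may assume that $\xi(y_k,0)$ converges, and we call the limit $e_*$. Given $\varepsilon>0$, fix $k$ such that
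\[
y_k\in B_{r_\varepsilon},\qquad|\omega(y_k,0)|>M_\varepsilon,\qquad|\xi(y_k,0)-e_*|<\varepsilon.
\]
Because $(y_k,0)$ is regular, these inequalities also hold at $(y_k,t)$ for all $t<0$ close to $0$. For almost every such $t$, assumption (A) with $y=y_k$ gives
\[
|\omega\times e_*|\leq2\varepsilon|\omega|+M_\varepsilon\qquad\text{on }B_{r_\varepsilon}\times\{t\}.
\]
By \eqref{eq:mu}, the upper limit of the quantity in \eqref{eq:planar} is at most $C\varepsilon$, with $C$ independent of $\varepsilon$. This proves \eqref{eq:planar}.
\end{proof}

We turn to the energy. Define the scale-invariant quantities
\begin{align*}
\E(r)&=\esssup_{-r^2<t<0}\frac1r\int_{B_r}|v|^2\,dx+\frac1r\int_{Q_r}|\nabla v|^2\,dx\,dt,\\
G(r)&=\frac1{r^{6/5}}\int_{-r^2}^0\|v(t)\|_{L^5(B_r)}^2\,dt,\qquad G^*(r)=\sup_{R\geq r}G(R).
\end{align*}
Since $v$ has been extended by zero, $G$ and $H$ are defined for all $r>0$, and they are bounded on $[\delta,\infty)$ for every $\delta>0$.

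Each flux term in \eqref{eq:LEI} contains a factor of $u$, a feature also exploited in \cite{HeXin1,KaLe,WaZh}. Together with \eqref{eq:morrey}, this leads to an estimate that is \emph{linear} in $G^*$, however strong the magnetic field is.

\begin{lemma}\label{lem:energy}
For $0<r\leq r_0/2$,
\begin{align}
\E(r)&\leq C\big(1+G^*(r)\big),\label{eq:energy}\\
D(r)^{2/3}&\leq C\sum_{j\geq1}2^{-5j/3}H(2^jr)^{2/3}+Cr^{5/3}.\label{eq:D}
\end{align}
\end{lemma}

\begin{proof}
Let $r\leq1$ and $p\in\{3/2,5/2\}$. Split the source of $P_1$ into its parts on $B_{2r}$ and on the shells $B_{2^jr}\setminus B_{2^{j-1}r}$, $j\geq2$. The first part is handled by the Calder\'on--Zygmund inequality. The pressure generated by the $j$-th shell has gradient at most $C(2^jr)^{-4}\int_{B_{2^jr}}|v|^2\,dx$ in $B_r$. Thus
\begin{equation}\label{eq:pressure}
\|P-(P)_r\|_{L^p(B_r)}\leq C\sum_{j\geq1}2^{-j(1+3/p)}\|v\|_{L^{2p}(B_{2^jr})}^2+Cr^{1+3/p}m(t).
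\end{equation}
Taking $p=3/2$ and the $L^{3/2}$ norm in time gives \eqref{eq:D}. Taking $p=5/2$ and integrating in time gives
\begin{equation}\label{eq:pressure2}
\frac1{r^{6/5}}\int_{-r^2}^0\|P-(P)_r\|_{L^{5/2}(B_r)}\,dt\leq C\sum_{j\geq1}2^{-j}G(2^jr)+Cr\leq C\big(1+G^*(r)\big).
\end{equation}

Now let $r\leq r_0/2$. Use \eqref{eq:LEI} with a standard cut-off that equals $1$ on $Q_r$ and vanishes near the parabolic boundary of $Q_{2r}$. By H\"older's inequality, with all norms taken over $B_{2r}$,
\[
\E(r)\leq CG(2r)+\frac C{r^2}\int_{-4r^2}^0\|u\|_{L^{5/3}}\Big(\|v\|_{L^5}^2+\|P-(P)_{2r}\|_{L^{5/2}}\Big)\,dt.
\]
Inserting \eqref{eq:morrey} and \eqref{eq:pressure2} proves \eqref{eq:energy}.
\end{proof}

\section{Proof of the Main Result.}\label{sec:proof}

Rotate coordinates so that $e_*=(0,0,1)$. Write $x_h=(x_1,x_2)$ and $\nabla^\perp=(-\partial_2,\partial_1,0)$, and let $\D$ be the unit disc in $\R^2$. We call a measurable field $U$ on $\R^3\times(-\infty,0)$ a \emph{critical planar flow} if it is divergence free, $U_3=0$, $\partial_3U=0$, and
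\begin{equation}\label{eq:U}
\|U(t)\|_{L^{5/3}(B_r(x))}\leq\Gamma r^{4/5}\qquad\text{for a.e. }t<0,\text{ all }x\in\R^3\text{ and all }r>0.
\end{equation}
This class is invariant under the scaling of the equations.

We first show that such a flow cannot sustain a magnetic field of critical growth. The reduction to two scalar equations is Zeldovich's \cite{Ze}. For the scalar equations we use the following result of Seregin, Silvestre, \v Sver\'ak and Zlato\v s \cite[Section 3]{SSSZ}. Let $d\in L^\infty BMO$ be a skew-symmetric matrix field, and let $\theta$ be a weak solution of
\begin{equation}\label{eq:divform}
\partial_t\theta=\nabla\cdot\big((\eta I+d)\nabla\theta\big)\qquad\text{in }Q_R
\end{equation}
that lies locally in $L^\infty L^2\cap L^2H^1$ and satisfies the local energy inequality. Then
\begin{equation}\label{eq:SSSZ}
\sup_{Q_{R/2}}|\theta|^2+\Big(\frac Rr\Big)^{2\alpha}\Big(\osc_{Q_r}\theta\Big)^2\leq\frac C{R^5}\int_{Q_R}\theta^2\,dx\,dt,\qquad0<r\leq R/2,
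\end{equation}
where $C$ and $\alpha>0$ depend only on $\eta$ and the norm of $d$.

\begin{lemma}\label{lem:liouville}
Let $U$ be a critical planar flow. Let $\beta$ be a divergence-free field that belongs to $L^2H^1(Q_R)$ for every $R$ and solves
\[
\beta_t-\eta\Delta\beta=\nabla\times(U\times\beta)
\]
in distributions on $\R^3\times(-\infty,0)$. If $\int_{Q_R}|\beta|^2\,dx\,dt\leq CR^3$ for all $R\geq1$, then $\beta=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: scalar equations.} Let $\theta\in L^2H^1(Q_R)$ be a distributional solution of
\begin{equation}\label{eq:scalar}
\theta_t-\eta\Delta\theta+\nabla\cdot(U\theta)=0.
\end{equation}
We check that \eqref{eq:SSSZ} applies. Write $U=\nabla^\perp\Psi$ with $\Psi=\Psi(x_h,t)$. By \eqref{eq:U} and the Poincar\'e inequality, $\|\Psi(t)\|_{BMO}\leq C\Gamma$. For a test function $\zeta$,
\begin{equation}\label{eq:form}
\int\theta\,U\cdot\nabla\zeta\,dx=\int\Psi\,(\partial_2\theta\,\partial_1\zeta-\partial_1\theta\,\partial_2\zeta)\,dx.
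\end{equation}
Thus \eqref{eq:scalar} has the form \eqref{eq:divform}, the non-zero entries of $d$ being $\pm\Psi$.

By \cite{CLMS}, the Jacobian in \eqref{eq:form} of two functions in $H^1(\R^3)$ has Hardy space norm at most $C\|\nabla\theta\|_2\|\nabla\zeta\|_2$. By extension and duality with $BMO$, the form \eqref{eq:form} is bounded on $H^1(B_R)\times H_0^1(B_R)$, uniformly in time. Hence $\theta_t\in L^2H^{-1}$, the function $\theta$ is continuous in time with values in $L^2_{loc}$, and $\zeta=\theta\phi$ is an admissible test function for any smooth cut-off $\phi$. For this choice the form equals $\frac12\int\theta^2\,U\cdot\nabla\phi\,dx$. This is clear for smooth $\theta$, and both expressions are continuous on $H^1(B_R)$. Therefore
\[
\frac{d}{dt}\int\theta^2\phi\,dx+2\eta\int|\nabla\theta|^2\phi\,dx=\int\theta^2\big(\phi_t+\eta\Delta\phi+U\cdot\nabla\phi\big)\,dx.
\]
This is the local energy identity, so \eqref{eq:SSSZ} holds. Applying the identity to $\theta$ minus a constant, with a cut-off at scale $2r$, and using \eqref{eq:U}, we also obtain
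\begin{equation}\label{eq:gradient}
\frac1{r^3}\int_{Q_r}|\nabla\theta|^2\,dx\,dt\leq C\Big(\osc_{Q_{2r}}\theta\Big)^2\leq C\Big(\frac rR\Big)^{2\alpha}\frac1{R^5}\int_{Q_R}\theta^2\,dx\,dt,\qquad r\leq R/4.
\end{equation}

\emph{Step 2: the axial field.} Since $U_3=0$, the component $\beta_3$ solves \eqref{eq:scalar}. By \eqref{eq:SSSZ}, $\sup_{Q_{R/2}}|\beta_3|^2\leq CR^{-2}$ for all $R\geq1$. Thus $\beta_3=0$.

\emph{Step 3: the transverse field.} Now $\partial_1\beta_1+\partial_2\beta_2=0$. Work in $\mathcal C=\D\times(-1,1)\times(-1,0)$, noting that $Q_1\subset\mathcal C\subset Q_2$. Fix $\varphi\in C_0^\infty(\D)$ with integral one. For almost every $(x_3,t)$ there is a unique $a(\cdot,x_3,t)\in H^1(\D)$ such that
\[
\beta=\nabla^\perp a,\qquad\int_\D a\,\varphi\,dx_h=0,
\]
and $\|a\|_{H^1(\D)}\leq C\|\beta\|_{L^2(\D)}$. The linear map $\beta\mapsto a$ commutes with difference quotients in $x_3$, so $a\in L^2H^1(\mathcal C)$.

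We have $U\times\beta=(U\cdot\nabla a)e_*$. The equation for $\beta$ therefore reads $\nabla^\perp g=0$, where
\[
g=a_t-\eta\Delta a+\nabla\cdot(Ua).
\]
The distribution $g$ is thus independent of $x_h$. Pairing it with $\varphi$ and using the normalization of $a$, we find
\[
g(x_3,t)=-\int_\D a\,\big(\eta\Delta\varphi+U\cdot\nabla\varphi\big)\,dx_h.
\]
Since $U$ is independent of $x_3$, \eqref{eq:U} bounds $U(t)$ in $L^{5/3}(\D)$. Hence
\[
|g(x_3,t)|\leq C\|a\|_{L^{5/2}(\D)}\leq C\|\beta\|_{L^2(\D)}.
\]

Let $c(x_3,t)$ solve $c_t-\eta\partial_3^2c=g$ on $(-1,1)\times(-1,0)$ with zero initial and boundary values. Then $\|c\|_{L^2H^1}\leq C\|\beta\|_{L^2(Q_2)}$, and $\nabla\cdot(Uc)=0$ because $U_3=0$. Consequently $\theta=a-c$ solves \eqref{eq:scalar} in $Q_1$, with
\[
\nabla^\perp\theta=\beta,\qquad\|\theta\|_{L^2(Q_1)}\leq C\|\beta\|_{L^2(Q_2)}.
\]
By \eqref{eq:gradient}, $r^{-3}\int_{Q_r}|\beta|^2\leq Cr^{2\alpha}\int_{Q_2}|\beta|^2$ for $r\leq1/4$, where $C$ depends only on $\eta$ and $\Gamma$. Applying this to the rescaled pair $(RU,R\beta)(Rx,R^2t)$ gives
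\[
\frac1{r^3}\int_{Q_r}|\beta|^2\,dx\,dt\leq C\Big(\frac rR\Big)^{2\alpha}\frac1{R^3}\int_{Q_{2R}}|\beta|^2\,dx\,dt,\qquad r\leq R/4.
\]
For fixed $r$ the right-hand side tends to zero as $R\to\infty$. Hence $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: blow-up limits.} Let $r_n\to0$ be any sequence of positive numbers, and set
\[
v_n=(u_n,b_n)=r_nv(r_nx,r_n^2t),\qquad S_n=\big(1+G^*(r_n)\big)^{1/2}.
\]
We claim that there are a critical planar flow $U$ and a subsequence along which, for every $R$,
\begin{equation}\label{eq:limits}
u_n\overset{*}{\rightharpoonup}U\quad\text{in }L^\infty L^{5/3}(Q_R),\qquad b_n/S_n\to0\quad\text{in }L^2L^5(Q_R).
\end{equation}

By \eqref{eq:morrey}, a subsequence of $u_n$ has a weak-$*$ limit $U$ that is divergence free and satisfies \eqref{eq:U}. By \eqref{eq:planar}, $(\nabla\times u_n)\times e_*\to0$ in $L^1(Q_R)$, so $\nabla\times U$ is parallel to $e_*$. Being divergence free, $\nabla\times U$ is then independent of $x_3$. For a.e. $t$ and every $s$, the field $U(\cdot+se_*,t)-U(\cdot,t)$ therefore has zero curl and zero divergence, and so is harmonic. By \eqref{eq:U}, its means over balls of radius $R$ are $O(1/R)$, so it vanishes. Thus $\partial_3U=0$. The first two components of $\nabla\times U$ now give $\nabla U_3=0$, and \eqref{eq:U} forces $U_3=0$. Hence $U$ is a critical planar flow.

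Since $G^*$ is non-increasing, \eqref{eq:energy} gives
\begin{equation}\label{eq:vn}
\esssup_{-R^2<t<0}\int_{B_R}|v_n|^2\,dx+\int_{Q_R}|\nabla v_n|^2\,dx\,dt\leq CRS_n^2,\qquad1\leq R\leq\frac{r_0}{2r_n}.
\end{equation}
So $\beta_n=b_n/S_n$ is bounded in $L^2H^1(Q_R)$, and $u_n\times\beta_n$ is bounded in $L^2L^{5/4}(Q_R)$. Equation \eqref{eq:b} is linear in the magnetic field, so it holds for the pair $(u_n,\beta_n)$ and bounds $\partial_t\beta_n$ in $L^2W^{-1,5/4}(Q_R)$. By the Aubin--Lions lemma, a subsequence of $\beta_n$ converges to some $\beta$ strongly in $L^2L^5(Q_R)$, for every $R$. The products $u_n\times\beta_n$ then converge to $U\times\beta$ in distributions. By \eqref{eq:vn}, $\beta$ satisfies the hypotheses of Lemma \ref{lem:liouville}. Hence $\beta=0$, which proves \eqref{eq:limits}.

\emph{Step 2: $G$ is bounded.} Suppose not. Then we can choose $r_n\to0$ with $G(r_n)\geq\frac12G^*(r_n)\to\infty$. For this sequence $S_n\to\infty$ and, for large $n$,
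\begin{equation}\label{eq:normal}
\|v_n/S_n\|_{L^2L^5(Q_1)}^2=\frac{G(r_n)}{1+G^*(r_n)}\geq\frac14.
\end{equation}
The fields $u_n/S_n$ tend to zero in $L^\infty L^{5/3}(Q_1)$ by \eqref{eq:morrey}, and they are bounded in $L^2L^6(Q_1)$ by \eqref{eq:vn}. By interpolation they tend to zero in $L^2L^5(Q_1)$. Together with \eqref{eq:limits}, this contradicts \eqref{eq:normal}.

\emph{Step 3: regularity.} By Step 2 and \eqref{eq:energy}, $\E$ is bounded on $(0,r_0/2]$. By interpolation $H$ is bounded on $(0,\infty)$, and by \eqref{eq:D}, $D$ is bounded on $(0,r_0/2]$.

Apply Step 1 to any sequence $r_n\to0$. The numbers $S_n$ are now bounded, so $v_n$ is bounded in $L^\infty L^2\cap L^2H^1(Q_R)$ and in $L^{10/3}(Q_R)$. Equation \eqref{eq:u} and the bound on $D$ show that $\partial_tu_n$ is bounded in $L^{3/2}W^{-1,3/2}(Q_R)$. The Aubin--Lions lemma, interpolation and \eqref{eq:limits} give $v_n\to(U,0)$ in $L^3(Q_R)$ along a subsequence. Thus, for every $R>0$,
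\[
H(Rr_n)\to H_U(R):=\frac1{R^2}\int_{Q_R}|U|^3\,dx\,dt,
\]
and $H_U$ is a bounded function.

The limit $U$ belongs to $L^\infty L^2\cap L^2H^1(Q_2)$ and is independent of $x_3$. Ladyzhenskaya's inequality in two dimensions gives $U\in L^4(\D\times(-1,0))$. By H\"older's inequality,
\[
H_U(R)\leq C\Big(\int_{-R^2}^0\int_{|x_h|<R}|U|^4\,dx_h\,dt\Big)^{3/4}\to0\qquad\text{as }R\to0.
\]
Finally, \eqref{eq:D} and dominated convergence give
\[
\limsup_{n\to\infty}\big(H(Rr_n)+D(Rr_n)\big)\leq H_U(R)+C\Big(\sum_{j\geq1}2^{-5j/3}H_U(2^jR)^{2/3}\Big)^{3/2}.
\]
The right-hand side tends to zero as $R\to0$, again by dominated convergence. Choosing first $R$ small and then $n$ large, we obtain $H(Rr_n)+D(Rr_n)\leq\varepsilon_*$. By Theorem \ref{thm:CKN}(i), the origin is regular.
\end{proof}

\begin{remark}
The critical bound \eqref{eq:morrey} needs less than (A). The same proof gives it whenever the large vorticity lies, at each time, in a double cone of fixed aperture about an arbitrary time-dependent axis. The vanishing of the angle is used only for \eqref{eq:planar}, that is, to bring in the anti-dynamo theorem. We do not know whether a fixed wide cone suffices for regularity in 3D MHD, as it does for 3D NSE \cite{LRT}.
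\end{remark}

\section{Global Regularity.}

We finish by deducing the criterion for the Cauchy problem. A \emph{Leray--Hopf solution} on $\R^3\times(0,T)$ is a weak solution $v\in L^\infty L^2\cap L^2H^1$ that attains its initial data in $L^2$ and satisfies the energy inequality from time $0$. We use the following classical facts (cf. \cite{SeTe}). Divergence-free data in $H^1(\R^3)$ generate a unique strong solution on a maximal interval $[0,T^*)$. This solution is smooth for $t>0$ and agrees with every Leray--Hopf solution having the same data. If $T^*<\infty$, then $\|\nabla v(t)\|_2$ is unbounded as $t\uparrow T^*$.

\begin{theorem}\label{thm:global}
Let $\nu,\eta>0$, and let $(u,b)$ be a Leray--Hopf solution of 3D MHD on $\R^3\times(0,T)$, $T<\infty$, with divergence-free data in $H^1(\R^3)$. Suppose there are $M\geq0$ and a function $\gamma\geq0$ with $\gamma(s)\to0$ as $s\downarrow0$ such that, for almost every $t\in(0,T)$ and almost all $x,y\in\R^3$,
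\[
|\xi(x,t)\times\xi(y,t)|\leq\gamma(|x-y|)\qquad\text{whenever }|\omega(x,t)|>M\text{ and }|\omega(y,t)|>M.
\]
Then $T^*>T$. In particular, $(u,b)$ is smooth on $\R^3\times(0,T]$.
\end{theorem}

\begin{proof}
Suppose $T^*\leq T$. With $P=\sum_{i,k}\mathcal R_i\mathcal R_k(u_iu_k-b_ib_k)$, the strong solution is a suitable weak solution in every cylinder $Q_\rho(x,T^*)$ with $\rho^2<T^*$. By continuity of $\omega$, the hypothesis implies (A) after translation and rescaling. Theorem \ref{thm:main} shows that every point $(x,T^*)$ is regular.

The energy bound makes $|v|^3+|P|^{3/2}$ integrable over $\R^3\times(0,T^*)$. For fixed $\rho$, Theorem \ref{thm:CKN}(i) therefore applies in $Q_\rho(x,T^*)$ for all sufficiently large $|x|$, with a uniform bound. Covering the remaining compact set by finitely many cylinders, we conclude that $v$ is bounded on $\R^3\times(T^*-\delta,T^*)$ for some $\delta>0$.

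Testing \eqref{eq:u} with $-\Delta u$ and \eqref{eq:b} with $-\Delta b$ gives
\[
\frac d{dt}\|\nabla v\|_2^2\leq C(\nu,\eta)\,\|v\|_\infty^2\,\|\nabla v\|_2^2.
\]
Hence $\|\nabla v(t)\|_2$ stays bounded as $t\uparrow T^*$, a contradiction.
\end{proof}

\begin{remark}
The choices $\gamma(s)=Cs$ and $\gamma(s)=Cs^{1/2}$ extend the criteria of \cite{CoFe93} and \cite{BeBe} to 3D MHD with their hypotheses unchanged. The theorem also shows that the restriction which \eqref{eq:HX} places on the magnitude of the vorticity is not needed for regularity.
\end{remark}

\end{document}
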